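\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[text={5.58in,8.5in},centering,letterpaper]{geometry}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{thmx}{Theorem}
\newtheorem{corox}[thmx]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\CP}{\mathbb{CP}^2}
\newcommand{\bCP}{\overline{\mathbb{CP}}{}^2}
\newcommand{\SP}{\mathrm{SP}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\mm}{\mathfrak m}
\newcommand{\Ll}{\mathcal L}
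\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}

\begin{document}

\title[Three-fold branched covers of $S^4$]{The stable classification of three-fold\\ branched covers of $S^4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which closed, oriented, smooth 4--manifolds become 3--fold branched covers of $S^4$ after connected sum with copies of $\CP$ and $\bCP$. There is a single obstruction, and it lies in a quotient of the fourth exterior power of the Alexander module. It vanishes whenever the first homology is generated by three elements, and it is strictly finer than the cup-length obstruction of Berstein and Edmonds. When it vanishes, the branching set can be taken to be a surface whose only singularities are cusps. A second, unstable obstruction shows that the number of summands needed is unbounded.
\end{abstract}

\maketitle

\section{Introduction}
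\label{sec:intro}

Hilden~\cite{Hil}, Hirsch~\cite{Hir} and Montesinos~\cite{Mon74} showed that three sheets suffice to present any closed, oriented 3--manifold as a branched cover of the sphere. In dimension four the corresponding number is four. Piergallini~\cite{Pie} proved that every closed, oriented 4--manifold is a 4--fold cover of $S^4$. Berstein and Edmonds~\cite{BE} proved that the degree of a branched cover $X\to S^4$ is at least the rational cup length of $X$, so the 4--torus is not a 3--fold cover. This leaves the problem of deciding which 4--manifolds are 3--fold covers of $S^4$.

The known constructions require special handle decompositions. Montesinos~\cite{Mon78} realized oriented 4--dimensional 2--handlebodies as irregular 3--fold covers of $B^4$. Blair, Cahn, Kjuchukova and Meier~\cite{BCKM} showed that a closed 4--manifold without 1--handles is an irregular 3--fold cover of $S^4$, branched along a surface with one cone singularity. They asked whether the same holds for all simply-connected 4--manifolds, and whether the singularity can be removed. More recent existence theorems, such as those of~\cite{BPZ}, use at least four sheets. As far as we know, cup length has been the only obstruction in degree three that applies to arbitrary branching sets.

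In this paper we solve the problem, for all fundamental groups, up to connected sum with complex projective planes. Let $\pi=\pi_1(X)$, let $R=\Z[H_1(X)]$, and let $A$ be the Alexander module of $\pi$ over $R$. The exterior powers of $A$ carry a Koszul differential $\partial$, and we set
$$G(\pi)=\Lambda^4A\big/\partial(\Lambda^5A).$$
In Section~\ref{subsec:theta} we construct a natural homomorphism $\theta\colon H_4(\pi;\Z)\to G(\pi)$. We write $[X]_\pi$ for the image of the fundamental class in $H_4(\pi;\Z)$, and $\theta(X)$ for $\theta([X]_\pi)$. A \emph{cusp} of a surface is a point where it is the cone on a trefoil.

\begin{thmx}
\label{thmx:main}
For a closed, connected, oriented, smooth 4--manifold $X$, the following are equivalent.
\begin{enumerate}
\item $\theta(X)=0$.
\item For all sufficiently large $k$, the manifold $X\#k(\CP\#\bCP)$ is an irregular 3--fold cover of $S^4$, branched along a surface that is smoothly embedded apart from finitely many cusps.
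\item Some 3--fold cover of $S^4$, with arbitrary branching set, admits a map of degree one to $X$.
\end{enumerate}
If these conditions hold, $b_1(X)\le 2$, and $H_1(X)$ has no 3--torsion, then the surface in (2) can be chosen with no singular points.
\end{thmx}

When $[X]_\pi=0$, condition (2) can also be obtained by doubling the covers of~\cite{Mon78} and applying Kreck's stable classification~\cite{Kre}. The substance of Theorem~\ref{thmx:main} lies in the remaining case, which includes all aspherical manifolds. Here the obstruction often vanishes for purely algebraic reasons.

\begin{corox}
\label{corox:three}
If $H_1(X)$ is generated by three elements, then $X\#k(\CP\#\bCP)$ is an irregular 3--fold cover of $S^4$ for all large $k$. If $H_1(X)=0$, the branching set can be taken to be a smoothly embedded surface.
\end{corox}

\begin{proof}
We have $\theta(X)=0$ by Lemma~\ref{lem:local}, so Theorem~\ref{thmx:main} applies.
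\end{proof}

For finite fundamental groups, topological cancellation gives a statement without stabilization.

\begin{corox}
\label{corox:finite}
For each finite group $\pi$ there is a constant $c(\pi)$ with the following property. Let $X$ be a closed, oriented, smooth 4--manifold with fundamental group $\pi$, non-spin universal cover, and $b_2^\pm(X)\ge c(\pi)$. Then $X$ is homeomorphic to a 3--fold cover of $S^4$ if and only if $\theta(X)=0$.
\end{corox}

\begin{proof}
Necessity follows from Theorem~\ref{thmx:main}. The group $H_4(\pi)$ is finite. For each $z\in\ker\theta$ that is represented by a 4--manifold with fundamental group $\pi$, Theorem~\ref{thmx:main} gives an irregular 3--fold cover $Y_z$ with $[Y_z]_\pi=z$ and with a summand $2\CP\#\bCP\cong\CP\#(S^2\times S^2)$. Let $c(\pi)$ be the largest of the numbers $b_2^\pm(Y_z)$.

Given $X$ with $[X]_\pi=z\in\ker\theta$, add copies of $\CP$ and $\bCP$ to $Y_z$ until its numbers $b_2^\pm$ agree with those of $X$. The result $Y$ is still a 3--fold cover, by move (M3) below. By Theorem~\ref{thm:kreck}, $X\#r(S^2\times S^2)\cong Y\#r(S^2\times S^2)$ for some $r$. Since $\pi$ is finite and $Y$ has an $S^2\times S^2$ summand, the cancellation theorem of Hambleton and Kreck~\cite[Theorem~B]{HK} shows that $X$ and $Y$ are homeomorphic.
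\end{proof}

Two further results show that Theorem~\ref{thmx:main} cannot be simplified. First, $\theta$ cannot be replaced by cup length.

\begin{thmx}
\label{thmx:cup}
There is a closed, oriented, smooth 4--manifold $X$ with finite first homology and with cup length at most three over every field, such that $\theta(X)\ne0$.
\end{thmx}

Second, the stabilization cannot be omitted, or even bounded.

\begin{thmx}
\label{thmx:unstable}
For every $k\ge1$ there is a closed, oriented, smooth 4--manifold $X_k$ with $\theta(X_k)=0$, such that $X_k\#Z$ is not a 3--fold cover of $S^4$ for any simply-connected $Z$ with $b_2(Z)<2k$.
\end{thmx}

Adding summands one at a time, we find a 4--manifold which is not a 3--fold cover of $S^4$ although its connected sum with $\CP$ is one. Theorem~\ref{thmx:unstable} rests on an identity in twisted cohomology that holds for all 3--fold covers (Proposition~\ref{prop:cross}).

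Our starting point is the fact, due to Smith~\cite{Smi} and Dold~\cite{Dol}, that a 3--fold cover $Y\to S^4$ determines a map from $S^4$ to the symmetric product $\SP^3Y$. The class $\theta(X)$ is the obstruction to representing $[X]$ by a map $S^4\to\SP^3X$. We show that every such map can be approximated by one that comes from a cover with only cusps. We then correct the fundamental group of this cover by tubing its branching set, and finish with Kreck's theorem. Gugnin~\cite{Gug} has used related algebraic structures to refine the Berstein--Edmonds bound. Homotopy-theoretic descriptions of branched covers up to cobordism appear in work of Brand~\cite{Bra} and Nagy~\cite{Nag}.

Theorem~\ref{thmx:main} says nothing new about simply-connected manifolds, and we do not settle the following question, which remains open.

\begin{question}[\cite{BCKM}]
Are all closed, simply-connected, smooth 4--manifolds 3--fold covers of $S^4$, without stabilization?
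\end{question}

By Theorem~\ref{thmx:unstable}, an affirmative answer cannot come from a cancellation argument that is valid for all fundamental groups.

\section{Background}
\label{sec:back}

This section fixes conventions and defines $\theta$. Unless we say otherwise, 4--manifolds are closed, connected, oriented and smooth, and homology has integer coefficients. We pass freely between smooth and PL structures.

\subsection{Branched covers and cusps}
\label{subsec:covers}

A \emph{branched cover} $f\colon Y\to S^4$ is a finite-to-one PL map that is an ordinary covering away from a subpolyhedron of codimension two, the \emph{branching set}. We choose orientations so that $f$ preserves them. The cover is \emph{simple} if every meridian of the branching set acts by a transposition. Connected, simple 3--fold covers are also called \emph{irregular}, and we refer to the three transpositions in $S_3$ as \emph{colors}.

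At a cusp we always require the trefoil to carry all three colors. The cover is then locally the map $(z,w)\mapsto(z,w^3+zw)$ of $\C^2$, with either orientation.

\begin{definition}
A simple 3--fold cover of $S^4$ is \emph{cuspidal} if its branching set is a surface, smoothly embedded apart from finitely many cusps. The surface may be disconnected or non-orientable.
\end{definition}

We use three standard modifications of a cuspidal cover $Y\to S^4$ with branching set $F$; compare~\cite{Mon78,IP,BCKM}. None of them changes the number of cusps.
\begin{enumerate}
\item[(M1)] In a ball disjoint from $F$, add an unknotted sphere colored $(i\,j)$. This joins sheets $i$ and $j$ by a tube $S^3\times[0,1]$.
\item[(M2)] Let $\alpha$ be an embedded arc that meets $F$ exactly in its endpoints, which are smooth points of $F$. Suppose that the meridians at its two ends, compared along $\alpha$, have the same color. Then the preimage of $\alpha$ consists of an arc and a circle. Tubing $F$ along $\alpha$ performs a surgery on this circle. Indeed, the double cover of $B^4$ branched along two trivial disks is $S^1\times B^3$, and the one branched along the tube is $D^2\times S^2$.
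\item[(M3)] Replace $F$ by its connected sum with a standard projective plane of normal Euler number $\pm2$. Since the quotient of $\CP$ by conjugation is $S^4$~\cite{Mas}, this replaces $Y$ by $Y\#\CP$ or $Y\#\bCP$, as we please.
\end{enumerate}

\subsection{Symmetric products}
\label{subsec:sp}

Let $K$ be a connected CW complex. We write the points of $\SP^nK=K^n/S_n$ as sums $x_1+\dots+x_n$. Adding a base point gives inclusions $\SP^nK\subset\SP^{n+1}K$, with union $\SP^\infty K$. For $n\ge2$ we have $\pi_1(\SP^nK)=H_1(K)$. The Dold--Thom theorem~\cite{DT} gives a homomorphism
$$D\colon\pi_4(\SP^3K)\longrightarrow\pi_4(\SP^\infty K)\cong H_4(K).$$
Since $\SP^\infty K$ is an $H$--space, $D$ is also defined on free homotopy classes.

A 3--fold cover $f\colon Y\to S^4$ determines a continuous map $\tau_f\colon S^4\to\SP^3Y$, which sends a point to the sum of its preimages, counted with local degrees. The next lemma is the basic property of Smith's transfer~\cite{Smi}. We allow $Y$ to be disconnected.

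\begin{lemma}
\label{lem:transfer}
For every map $g\colon Y\to K$ we have $D(\SP^3g\circ\tau_f)=g_*[Y]$.
\end{lemma}

\begin{proof}
Triangulate so that $f$ is simplicial, and order the vertices of $S^4$. This orders the vertices of each simplex of $Y$. Then $\tau_f$ is the realization of the simplicial map that sends a simplex to the sum of its lifts, with multiplicities. The Dold--Thom isomorphism assigns to such a map the image of the fundamental cycle of $S^4$ under its linear extension. That image is the fundamental cycle of $Y$. Now push forward by $g$.
\end{proof}

\subsection{The Alexander module and the obstruction}
\label{subsec:theta}

Let $\pi$ be a finitely generated group with abelianization $H$. Let $R=\Z[H]$, and let $I\subset R$ be the augmentation ideal. The \emph{Alexander module} $A=A(\pi)$ is the $R$--module generated by symbols $d\gamma$, for $\gamma\in\pi$, subject to
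$$d(\gamma\delta)=d\gamma+\gamma\,d\delta.$$
If $\pi_1(K)=\pi$, then $A=H_1(K,*;R)$. If $\pi=\langle x_i\mid r_j\rangle$, then $A$ is generated by the $dx_i$ with relations $dr_j=0$. The map $\partial(d\gamma)=\gamma-1$ extends to a derivation $\partial$ of the exterior algebra $\Lambda^*_RA$. As in the introduction, $G(\pi)=\Lambda^4A/\partial(\Lambda^5A)$.

For 2--complexes, the following computation is close to the cell structures of Kallel and Salvatore~\cite{KS}.

\begin{proposition}
\label{prop:relative}
If $\pi_1(K)=\pi$, there is an isomorphism of $R$--modules
$$\pi_4(\SP^\infty K,\SP^3K)\cong G(\pi),$$
which is natural in $K$.
\end{proposition}

\begin{proof}
We may take $K$ to be a simplicial set with one vertex. Then $P=\SP^\infty K$ is, in each degree, the free commutative monoid on the simplices other than the base point. Its universal cover $\wt P$ is again a simplicial commutative monoid. Let $\wt P_n$ be the preimage of $\SP^nK$. Then $\Z[\wt P]$ is a simplicial commutative $R$--algebra, it is a polynomial algebra in each degree, and the submodules $\Z[\wt P_n]$ form its filtration by polynomial degree. Hence
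$$\Z[\wt P_n]/\Z[\wt P_{n-1}]=\Sym^n_RC,\qquad\text{where }C=\Z[\wt P_1]/\Z[\wt P_0].$$
The simplicial module $C$ is degreewise free, with $H_0(C)=0$ and $H_1(C)=A$.

For any degreewise free $C$ with $H_0(C)=0$, the d\'ecalage theorem of Quillen and Illusie \cite{Qui}, \cite[I.4.3.2.1]{Ill} says that $H_i(\Sym^nC)=0$ for $i<n$, and that multiplication induces an isomorphism $\Lambda^nH_1(C)\cong H_n(\Sym^nC)$. Therefore
$$H_i(\wt P,\wt P_n)=0\ \text{ for }i\le n,\qquad H_n(\wt P_n,\wt P_{n-1})=\Lambda^nA.$$
The filtration is multiplicative, so the boundary maps $\Lambda^nA\to\Lambda^{n-1}A$ of the triples form a derivation. For $n=1$ the boundary map is $\partial$. It follows that $H_4(\wt P,\wt P_3)=\Lambda^4A/\partial(\Lambda^5A)$. Both $\wt P$ and $\wt P_3$ are simply-connected, so the relative Hurewicz theorem completes the proof.
\end{proof}

\begin{definition}
The homomorphism $\theta$ is the composite
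$$H_4(K)\cong\pi_4(\SP^\infty K)\longrightarrow\pi_4(\SP^\infty K,\SP^3K)\cong G(\pi).$$
\end{definition}

By exactness, the kernel of $\theta$ is the image of $D$. By naturality, $\theta$ factors through $H_4(K)\to H_4(\pi)$, and it commutes with the maps induced by group homomorphisms. Finally, $H$ acts trivially on $\pi_4(\SP^\infty K)$, so the image of $\theta$ is annihilated by $I$.

\begin{lemma}
\label{lem:local}
Let $z\in H_4(\pi)$. If $\theta(z)$ vanishes in the localization $G(\pi)_\mm$ for every maximal ideal $\mm\supset I$, then $\theta(z)=0$. In particular, $\theta$ is identically zero if $H$ is generated by three elements.
\end{lemma}

\begin{proof}
If $\theta(z)\ne0$, its annihilator is a proper ideal containing $I$. So $\theta(z)$ survives in $G(\pi)_\mm$ for any maximal ideal $\mm$ containing the annihilator. For the last statement, note that $A/IA=H$. By Nakayama's lemma, $A_\mm$ is generated by three elements whenever $\mm\supset I$, and so $\Lambda^4A_\mm=0$.
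\end{proof}

\subsection{Stable diffeomorphism}
\label{subsec:kreck}

We need the following form of Kreck's classification; see \cite[Theorem~C]{Kre} and~\cite{KPT}.

\begin{theorem}[Kreck]
\label{thm:kreck}
Suppose that an isomorphism $\pi_1(Y)\cong\pi_1(X)=\pi$ takes $[Y]_\pi$ to $[X]_\pi$. Then
$$Y\#a\,\CP\#b\,\bCP\cong X\#a'\,\CP\#b'\,\bCP$$
for some $a,b,a',b'\ge0$. If, in addition, $X$ and $Y$ have non-spin universal covers, equal signatures and equal Euler characteristics, then $Y\#r(S^2\times S^2)\cong X\#r(S^2\times S^2)$ for some $r$.
\end{theorem}

\section{Proof of the main theorem}
\label{sec:proof}

We first turn a map $S^4\to\SP^3X$ into a cuspidal cover. We then control the fundamental group of the cover and its cusps.

\subsection{Filling covers of spheres}
\label{subsec:fill}

The covers in this subsection need not be connected. Without cusps, the case $k=4$ of the next lemma would be false; see~\cite{KO} for that extension problem.

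\begin{lemma}
\label{lem:fill}
Let $m\le3$ and $1\le k\le4$. Every simple $m$--fold cover of $S^{k-1}$ branched along a submanifold extends to a simple $m$--fold cover of $B^k$. The new branching set is a properly embedded smooth submanifold, except that it may have cusps when $m=3$ and $k=4$.
\end{lemma}

\begin{proof}
For $k=1$, choose a bijection between the two fibers. For $k=2$, write the monodromy as a product of transpositions.

For $k=3$, the cover is described by transpositions $t_1,\dots,t_n$ with product $1$. If $n=2$, then $t_1=t_2$. If $n>2$ and $t_1\ne t_2$, then Hurwitz moves on the first two entries can change $t_2$ into any of the three colors, and in particular into $t_3$. So for $n>0$ we may assume that two adjacent entries are equal. Join the corresponding branch points by an arc in a collar of the boundary, and induct on $n$.

For $k=4$, we are given a colored link diagram. We simplify it by colored cobordisms, and induct on the number of crossings. A crossing at which only one color appears can be smoothed by a band move. So assume that all three colors appear at every crossing. If each component passes only over or only under, then the link is an unlink. It bounds trivial disks, across which the coloring extends. This finishes the case $m\le2$ as well, since no crossings then remain.

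Otherwise some edge $e$ of the diagram runs from a crossing $v$, where it passes over, to a crossing $w$, where it passes under. We have $v\ne w$, because no crossing is monochromatic. The two under-edges at $v$ lie on opposite sides of $e$, and they carry the two colors different from that of $e$. The over-strand at $w$ carries one of these two colors on both sides of $e$. Hence, on one side of $e$, the adjacent edges at $v$ and $w$ have the same color. Join them by a band parallel to $e$.

After this band move, $v$ and $w$ form a clasp, that is, a two-strand braid $\sigma^{\pm2}$ on strands of different colors. Replace it by $\sigma^{\mp1}$. This is Montesinos's move~\cite{Mon85}. The two braids together form a trefoil carrying three colors, so the move is realized by a cobordism with one cusp. The number of crossings has dropped by one.
\end{proof}

\subsection{From maps to covers}
\label{subsec:approx}

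For an open set $U\subset\R^N$, let $\Delta=\{3x: x\in U\}\subset\SP^3U$.

\begin{proposition}
\label{prop:approx}
For every map $\varphi\colon S^4\to\SP^3U$ there are a cuspidal cover $f\colon Y\to S^4$, with $Y$ possibly disconnected, and a map $g\colon Y\to U$, such that $\psi=\SP^3g\circ\tau_f$ is homotopic to $\varphi$. If $\varphi$ misses $\Delta$, then $f$ can be chosen without cusps.
\end{proposition}

\begin{proof}
Give $\SP^3\R^N$ the metric
$$\operatorname{dist}\Big(\sum x_i,\sum y_i\Big)=\min_{\nu\in S_3}\max_i|x_i-y_{\nu(i)}|.$$
Fix a small $\delta>0$, and triangulate $S^4$ so that the image under $\varphi$ of each simplex has diameter at most $\delta$. Put $\delta_0=0$ and $\delta_k=6\delta_{k-1}+7\delta$. We construct $f$ and $g$ over the $k$--skeleton, by induction on $k$, so that $\psi$ is within $\delta_k$ of $\varphi$ there. Over a vertex $v$, take three points and let $g$ send them to the points of $\varphi(v)$.

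Let $\sigma$ be a $k$--simplex with $k\geq 1$. Choose $s\in\sigma$, write $\varphi(s)=x_1+x_2+x_3$, and put $\rho=\delta_{k-1}+\delta$. On $\partial\sigma$, the map $\psi$ is within $\rho$ of $\varphi(s)$. Let $Q$ be a component of the union of the closed balls of radius $\rho$ about the $x_i$, and let $m$ be the number of indices $i$ with $x_i\in Q$. Then $g^{-1}(Q)$ meets $f^{-1}(\partial\sigma)$ in an open and closed subset, which is a simple $m$--fold cover of $\partial\sigma$. Extend this cover across $\sigma$ by Lemma~\ref{lem:fill}, and extend $g$ across it with values in the convex hull of $Q$.

Do this for each component $Q$. At most one component has $m\ge2$, so the union of the extensions is a simple 3--fold cover of $\sigma$, with a branching set as in Lemma~\ref{lem:fill}. Each convex hull has diameter at most $6\rho$. Thus $\psi$ is within $6\rho+\delta=\delta_k$ of $\varphi$ on $\sigma$, and the induction is complete.

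To see that the branching sets fit together, thicken each $k$--simplex to a $k$--handle, and take the product of its cover with the transverse $(4-k)$--disk. The branching set meets each handle in a proper surface, and these surfaces glue to a closed surface that is locally flat away from the cusps. So $f$ is cuspidal.

Since $\varphi(S^4)$ is compact, all the convex hulls lie in $U$ when $\delta$ is small. Since $\SP^3U$ is an ANR, $\psi$ is then homotopic to $\varphi$. Cusps arise only when $m=3$, which forces the points $x_i$ to lie within $4\rho$ of one another. If $\varphi$ misses $\Delta$, this cannot happen for small $\delta$.
\end{proof}

\subsection{Lifting arcs to circles}
\label{subsec:arcs}

The third sheet allows us to perform surgery on an arbitrary element of the fundamental group.

\begin{lemma}
\label{lem:arcs}
Let $f\colon Y\to S^4$ be a cuspidal cover with $Y$ connected. Every element of $\Gamma=\pi_1(Y)$ is represented, up to free homotopy, by the circle lying over an arc as in (M2).
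\end{lemma}

\begin{proof}
Let $F$ be the branching set. Choose $s\in S^4\setminus F$ with preimages $y_1,y_2,y_3$, and choose paths in $Y$ from the base point $y_1$ to $y_2$ and $y_3$. Suppose that a loop at $s$ in $S^4\setminus F$ has a lift from $y_i$ to $y_j$. Closing this lift up with the chosen paths gives an element of $\Gamma$, which we record as the $(i,j)$ entry of a matrix. This defines a homomorphism $\omega$ from $\pi_1(S^4\setminus F,s)$ to the group of $3\times3$ monomial matrices with entries in $\Gamma$.

A based meridian of color $(i\,j)$ is sent to a matrix $s_{ij}(\gamma)$. This matrix has $\gamma$ in position $(i,j)$, has $\gamma^{-1}$ in position $(j,i)$, and has $1$ in the remaining diagonal position. Let $L_{ij}\subset\Gamma$ be the set of all $\gamma$ that arise in this way. It is nonempty, since the monodromy is onto $S_3$, and $L_{ji}=L_{ij}^{-1}$. Conjugates of meridians are meridians, and for distinct $i,j,k$ we have
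$$s_{ij}(\gamma)\,s_{jk}(\gamma')\,s_{ij}(\gamma)=s_{ik}(\gamma\gamma').$$
Hence $L_{ij}L_{jk}\subset L_{ik}$.

Choose the two paths to be lifts of meridians, so that $1\in L_{12}$ and $1\in L_{13}$. The inclusions above show in turn that every $L_{ij}$ contains $1$, that all the $L_{ij}$ are equal to one set $L$, and that $L$ is a subgroup. Meridians generate $\pi_1(S^4\setminus F)$, so every matrix in the image of $\omega$ has its entries in $L$. On the other hand, any $\gamma\in\Gamma$ is represented by a loop missing $f^{-1}(F)$. The matrix of the projection of that loop has $(1,1)$ entry $\gamma$. Therefore $L=\Gamma$.

Given $\gamma$, choose meridians with images $s_{12}(1)$ and $s_{12}(\gamma)$. Their tails together form an arc with endpoints on $F$, which we may take to be embedded. The circle over this arc represents $\gamma$.
\end{proof}

\subsection{Avoiding cusps}
\label{subsec:cusps}

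\begin{lemma}
\label{lem:diagonal}
Suppose that $r=b_1(X)\le2$ and that $H=H_1(X)$ has no 3--torsion. Then $X$ has an embedding in some $\R^N$, with open tubular neighborhood $U$, such that every map $S^4\to\SP^3U$ is homotopic to one that misses $\Delta$.
\end{lemma}

\begin{proof}
Let $N\ge9$, and identify $U'=T^r\times\R^{N-r}$ with an open subset of $\R^N$. Choose an embedding $X\to U'$ that induces the quotient map $H\to H/\mathrm{torsion}$. Let $U\subset U'$ be a tubular neighborhood of its image, and put $M=\SP^3U$ and $M'=\SP^3U'$.

Taking barycenters shows that $\Delta$ has a neighborhood in $M$ of the form $U\times cL$. Here $cL$ is the open cone on $L=S^{2N-1}/S_3$, and $S^{2N-1}$ is the unit sphere in the space of triples of vectors with sum zero.

We claim that $L$ is 2--connected. The action of $S_3$ is free outside three disjoint $(N-1)$--spheres, each of which is fixed by one transposition. So $L$ is the homotopy pushout of
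$$S^{2N-1}\times_{S_3}ES_3\longleftarrow S^{N-1}\times B(\Z/2)\longrightarrow S^{N-1}.$$
In low dimensions this agrees with the mapping cone of $B(\Z/2)\to BS_3$. A transposition normally generates $S_3$, the map $H_1(\Z/2)\to H_1(S_3)$ is an isomorphism, and $H_2(S_3)=0$. The claim follows.

By van Kampen's theorem, $\pi_1(M\setminus\Delta)\cong\pi_1(M)=H$. The image of $\pi_1(\Delta)$ in $H$ is $3H$. So the components of the preimage of $\Delta$ in the universal cover of $M$ are indexed by $H/3H$. Excision in the universal cover and the relative Hurewicz theorem now give
$$\pi_4(M,M\setminus\Delta)\cong H_3(L)\otimes\Z[H/3H].$$
The same holds for $M'$ and its diagonal $\Delta'$, compatibly with the inclusion. Since $H$ has no 3--torsion, $H/3H\cong H_1(U')/3H_1(U')$. Therefore
$$\pi_4(M,M\setminus\Delta)\longrightarrow\pi_4(M',M'\setminus\Delta')$$
is an isomorphism.

The space $M'\simeq\SP^3T^r$ is contractible for $r=0$ and is homotopy equivalent to a circle for $r=1$. For $r=2$, the Abel--Jacobi map makes $\SP^3T^2$ a $\CP$--bundle over $T^2$. In all three cases $\pi_4(M')=0$. Hence $\pi_4(M)\to\pi_4(M,M\setminus\Delta)$ is zero, which proves the lemma.
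\end{proof}

\subsection{Proof of Theorem~\ref{thmx:main}}
\label{subsec:proof}

\begin{proof}
Condition (2) implies (3), because $X\#k(\CP\#\bCP)$ collapses onto $X$ with degree one.

Assume (3), and let $f\colon Y\to S^4$ be a 3--fold cover with a map $g\colon Y\to X$ of degree one. By Lemma~\ref{lem:transfer}, $[X]=D(\SP^3g\circ\tau_f)$. The image of $D$ is the kernel of $\theta$, so (1) holds.

Assume (1), and let $U\simeq X$ be an open tubular neighborhood of $X$ in some $\R^N$. There is a map $\varphi\colon S^4\to\SP^3U$ with $D(\varphi)=[X]$. Proposition~\ref{prop:approx} and Lemma~\ref{lem:transfer} give a cuspidal cover $Y\to S^4$ and a map $g\colon Y\to U$ with $g_*[Y]=[X]$.

We modify $Y$ and $g$ in two stages. Each modification is a surgery whose trace maps to $U$, so $g_*[Y]$ does not change. First, in move (M1) we may extend $g$ across the new tube along any path in $U$ with the appropriate endpoints. Finitely many such moves make $Y$ connected and $g_*\colon\pi_1(Y)\to\pi_1(U)$ surjective. Second, since $\pi_1(U)$ is finitely presented, the kernel of $g_*$ is normally generated by finitely many elements. By Lemma~\ref{lem:arcs}, we can kill these one at a time by moves (M2). The map $g$ extends across each of these surgeries, because the surgery circle is null-homotopic in $U$.

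Now $g$ induces an isomorphism of fundamental groups that takes $[Y]_\pi$ to $[X]_\pi$. By Theorem~\ref{thm:kreck}, for every large $k$ the manifold $X\#k(\CP\#\bCP)$ is a connected sum of $Y$ with copies of $\CP$ and $\bCP$. By (M3) it is a cuspidal cover, and (2) holds.

For the last statement, choose $U$ as in Lemma~\ref{lem:diagonal}. We may then assume that $\varphi$ misses $\Delta$. Proposition~\ref{prop:approx} gives a cover without cusps, and the moves (M1)--(M3) introduce none.
\end{proof}

\begin{remark}
The proof gives an exact criterion for removing the singularities, for any fundamental group. Take $N\ge9$. Some $X\#k(\CP\#\bCP)$ is an irregular 3--fold cover branched along a smooth surface if and only if $[X]=D(\varphi)$ for a map $\varphi\colon S^4\to\SP^3U\setminus\Delta$. We have just proved sufficiency. For necessity, let $f$ be such a cover, and perturb the collapse map from its total space to $U$ to an embedding $g$. Every fiber of $f$ has at least two points, so $\SP^3g\circ\tau_f$ misses $\Delta$.
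\end{remark}

\section{Examples}
\label{sec:examples}

We now construct the manifolds of Theorems~\ref{thmx:cup} and~\ref{thmx:unstable}.

\subsection{Beyond cup length}
\label{subsec:cup}

\begin{example}
\label{ex:torus}
Let $\pi=\Z^4$, with basis $t_1,\dots,t_4$. The module $A$ is generated by the $dt_i$, with relations $(t_i-1)dt_j=(t_j-1)dt_i$. So $G(\pi)=\Lambda^4A\cong R/I=\Z$, and
$$\theta(T^4)=n\;dt_1\wedge dt_2\wedge dt_3\wedge dt_4$$
for some integer $n$. Every stabilization of $T^4$ has rational cup length four, so none is a 3--fold cover~\cite{BE}. By Theorem~\ref{thmx:main}, $n\ne0$.
\end{example}

\begin{proof}[Proof of Theorem~\ref{thmx:cup}]
Let $p$ be a prime that does not divide $n$, and let $t$ generate $\pi_1(S^1\times S^3)$. Form $X$ from $T^4\#(S^1\times S^3)$ by surgery on circles representing $t_1^p,\dots,t_4^p$ and $t_4t^{-p}$. Then $H_1(X)=(\Z/p)^3\times\Z/p^2$. The trace of the surgeries shows that $[X]_\pi$ is the image of $[T^4]$ under $\Z^4\to\pi=\pi_1(X)$. Since $t_4=t^p$, naturality gives
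$$\theta(X)=n\,(1+t+\dots+t^{p-1})\;dt_1\wedge dt_2\wedge dt_3\wedge dt.$$

The module $A$ is generated by $dt_1,dt_2,dt_3$ and $dt$, so $\Lambda^5A=0$. Map $R$ to $R'=\F_p[t]/(t^p-1)$ by sending each $t_i$ to $1$. The relations in $A$ come from the relators $[t_i,t_j]$ and $t_i^p$, where $1\le i,j\le4$. They are
$$(t_i-1)dt_j=(t_j-1)dt_i,\qquad(1+t_i+\dots+t_i^{p-1})dt_i=0,$$
and all of them become trivial over $R'$. Hence $A\otimes_RR'$ is free of rank four, and $G(\pi)\otimes_RR'\cong R'$. The image of $\theta(X)$ in $R'$ is $n(1+t+\dots+t^{p-1})$, which is nonzero.

Over any field, cup length four would require four classes $a_1,\dots,a_4$ of degree one with nonzero product. Their product evaluates on $[X]$ as $\pm\det(a_i(t_j))$. In characteristic $p$ we have $a_i(t_4)=p\,a_i(t)=0$, and in other characteristics $H^1$ vanishes. So the cup length is at most three.
\end{proof}

\subsection{An unstable obstruction}
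\label{subsec:cross}

For a character $\chi\colon\pi_1(X)\to\C^\times$, let $H^*(X;\chi)$ denote cohomology with coefficients in the associated rank one local system. The following product is modeled on the adjoint in a cubic algebra. Its construction uses the presentation of a branched cover as an orbit map, as in~\cite{BE}.

\begin{proposition}
\label{prop:cross}
Let $f\colon X\to S^4$ be a 3--fold cover, with arbitrary branching set, and let $\chi$ be a character. There are bilinear maps
$$\times\colon H^1(X;\chi^{\pm1})\times H^1(X;\chi^{\pm1})\longrightarrow H^2(X;\chi^{\mp1})$$
such that, for all $\xi,\xi'\in H^1(X;\chi)$ and $\eta,\eta'\in H^1(X;\chi^{-1})$,
$$(\xi\times\xi')(\eta\times\eta')=-2\,\xi\xi'\eta\eta'\quad\text{in }H^4(X;\C).$$
Consequently, the fourfold cup product pairing
$$\Lambda^2H^1(X;\chi)\times\Lambda^2H^1(X;\chi^{-1})\longrightarrow\C$$
has rank at most $\dim H^2(X;\chi)$.
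\end{proposition}

\begin{proof}
Let $\wh X=\{(x_1,x_2,x_3)\in X^3: x_1+x_2+x_3\in\tau_f(S^4)\}$. This is a compact polyhedron on which $S_3$ acts with quotient $S^4$. The first projection identifies $\wh X/(2\,3)$ with $X$. We use a subscript $i$ for pull-back under the $i$th projection.

With complex coefficients, the cohomology of the quotient by a finite group is the invariant part of the cohomology. So $\alpha\mapsto\alpha_1$ is injective, also for twisted coefficients, and its image consists of the classes invariant under $(2\,3)$. For $\alpha\in H^2(X;\C)$, the sum $\alpha_1+\alpha_2+\alpha_3$ lies in $H^2(S^4;\C)=0$. A class $\gamma\in H^4(X;\C)$ is pulled back from $S^4$, so $\gamma_1=\gamma_2=\gamma_3$. It follows that, for $\alpha,\beta\in H^2(X;\C)$,
\begin{equation}
\label{eq:trace}
\alpha_2\beta_3+\alpha_3\beta_2=(\alpha_2+\alpha_3)(\beta_2+\beta_3)-(\alpha\beta)_2-(\alpha\beta)_3=-(\alpha\beta)_1.
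\end{equation}

Let $\Ll$ be the local system of $\chi$. The group $S_3$ acts on $\Ll_1\otimes\Ll_2\otimes\Ll_3$ by permuting the factors. Since $\Ll$ has rank one, the stabilizer of a point acts trivially on the fiber over that point. So this local system descends to $S^4$, where it is trivial. A trivialization gives mutually dual isomorphisms
$$\Ll_2\otimes\Ll_3\cong\Ll_1^{-1},\qquad\Ll_2^{-1}\otimes\Ll_3^{-1}\cong\Ll_1,$$
which are equivariant for $(2\,3)$. We may therefore define
$$(\xi\times\xi')_1=\xi_2\xi_3'+\xi_3\xi_2',\qquad(\eta\times\eta')_1=\eta_2\eta_3'+\eta_3\eta_2'.$$
The product of these two classes is
$$-(\xi\eta)_2(\xi'\eta')_3-(\xi\eta)_3(\xi'\eta')_2+(\xi\eta')_2(\xi'\eta)_3+(\xi\eta')_3(\xi'\eta)_2.$$
All the classes in parentheses lie in $H^2(X;\C)$. By~\eqref{eq:trace}, the product equals
$$(\xi\eta\xi'\eta')_1-(\xi\eta'\xi'\eta)_1=-2(\xi\xi'\eta\eta')_1.$$
This proves the identity. It shows that the pairing factors through $\eta\times\eta'\in H^2(X;\chi)$, which gives the bound on the rank.
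\end{proof}

\subsection{The need for stabilization}
\label{subsec:unstable}

\begin{example}
\label{ex:double}
Let $\zeta=e^{i\pi/3}$, let $\Lambda=\Z[\zeta]^2$, and let $T=\C^2/\Lambda$. The cyclic group $C=\langle\zeta\rangle$ of order six acts on $T$ by scalar multiplication, freely away from finitely many points. Remove an invariant family of small open balls about these points to obtain $T^\circ$. Let $W=T^\circ/C$, and let $X_1$ be the double of $W$. The double of $T^\circ$ is a cyclic cover of $X_1$, which defines a character $\chi\colon\pi_1(X_1)\to C\subset\C^\times$.
\end{example}

\begin{proof}[Proof of Theorem~\ref{thmx:unstable}]
Let $X_k$ be the connected sum of $k$ copies of $X_1$, and let $Z$ be simply-connected. Extend $\chi$ to $X=X_k\#Z$, using the same character on each copy of $X_1$. The associated 6--fold cover $\wt X$ is obtained by gluing $2k$ punctured copies of $T$ and six punctured copies of $Z$ along 3--spheres. The groups $H^*(X;\chi^{\pm1})$ are the eigenspaces of $H^*(\wt X;\C)$ on which the generator of $C$ acts by $\zeta^{\pm1}$.

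The eigenvalues on $H^2(T;\C)$ are $1$ and $\zeta^{\pm2}$, and the copies of $Z$ are permuted freely. By the Mayer--Vietoris sequence,
$$\dim H^2(X;\chi)=b_2(Z).$$

Consider one copy of $T$, and let $B\subset T$ be the union of the balls removed from it. The classes $dz_1,dz_2$ and $d\bar z_1,d\bar z_2$ in $H^1(T;\C)$ have eigenvalues $\zeta$ and $\zeta^{-1}$, respectively, and their product is nonzero. They lift to eigenvectors in $H^1(T,B;\C)$, which extend by zero to $\wt X$. Classes from different copies of $T$ have zero product. So the pairing in Proposition~\ref{prop:cross} has rank at least $2k$. If $X$ is a 3--fold cover of $S^4$, it follows that $b_2(Z)\ge2k$.

It remains to show that $\theta(X_k)=0$. The class $[X_k]_\pi$ is the sum of the images of the classes of the summands, so it suffices to treat $\pi=\pi_1(X_1)$. This is the fundamental group of a graph of groups with two vertex groups, both equal to $\pi_1(W)=\Lambda\rtimes C$. There is one edge for each boundary component of $W$. The edge groups inject into $C$, with images $C_0,\dots,C_m$, and the edge at the origin has $C_0=C$. We use that edge to identify the two copies of $C$, and we write $g\in\pi$ for their common generator $\zeta$.

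Let $\bar\pi$ be the quotient of $\pi$ by the normal closure of the two copies of $\Lambda$. Then
$$\bar\pi=\langle C,s_1,\dots,s_m\mid[s_i,C_i]=1\rangle.$$
Since $H_4(C)=0$, the Mayer--Vietoris sequence of this HNN extension embeds $H_4(\bar\pi)$ in $\bigoplus_{i\ge1}H_3(C_i)$. The group $H_4(C_i\times\langle s_i\rangle)$ maps onto the $i$th summand, so these groups generate $H_4(\bar\pi)$. Each $C_i\times\langle s_i\rangle$ is generated by two elements. By Lemma~\ref{lem:local} and naturality, $\theta$ vanishes on all of $H_4(\bar\pi)$.

Finally, $\zeta-1$ is a unit in $\Z[\zeta]$. So each element $u$ of either copy of $\Lambda$ is a commutator $[g,v]$, with $v$ in the same copy. Thus $\pi$ and $\bar\pi$ have the same abelianization, and $A(\bar\pi)=A(\pi)/J$, where $J$ is the submodule generated by these elements $du$. Since $v$ is trivial in homology, $d[g,v]=(g-1)\,dv$. Hence $J=IJ$. The module $J$ is finitely generated, so Nakayama's lemma gives $J_\mm=0$ for every maximal ideal $\mm\supset I$. Therefore $G(\pi)_\mm\to G(\bar\pi)_\mm$ is an isomorphism for all such $\mm$. The image of $\theta(X_1)$ in $G(\bar\pi)$ is zero, so $\theta(X_1)=0$ by Lemma~\ref{lem:local}.
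\end{proof}

In these examples $b_1(X_k)$ grows with $k$. We do not know whether stabilization is ever needed under the hypothesis of Corollary~\ref{corox:three}.

\begin{problem}
Decide whether every 4--manifold whose first homology is generated by three elements is a 3--fold cover of $S^4$.
\end{problem}

\end{document}
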